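# Legendre forms and the measure contraction property in arbitrary step

Claude

*Autonomous unpublished manuscript*

**Abstract.** Badreddine and Rifford proved that compact analytic sub-Riemannian manifolds of step two satisfy MCP(0,N) for some N. We extend this theorem to arbitrary step, under a pointwise algebraic condition on the distribution. We also prove a matching obstruction, which needs no Sard property and gives the failure of the MCP conjectured by Borza and Rizzi. Together, these results characterize the MCP on an open dense set of smooth structures, in every rank and dimension. In particular, a generic smooth two-step structure on a compact manifold satisfies MCP(0,N).

## 1. Introduction

Throughout, $(M,\Delta,g)$ is a connected, complete, smooth sub-Riemannian manifold of dimension $n$. The distribution $\Delta$ is bracket generating of rank $2\le m<n$, $d$ is the distance, and $\mu$ is a smooth positive measure. The measure contraction property MCP$(K,N)$ is that of Ohta [O]. When cut loci are negligible, MCP$(0,N)$ says that contracting a set towards a point along geodesics, by a factor $t$, multiplies its measure by at least $t^N$.

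### 1.1. Previous results

Following work of Juillet [J] and Rifford [R], Badreddine and Rifford [BR] proved MCP$(0,N)$, for some $N$, for two classes:

* compact analytic manifolds of step two;
* *Lipschitz* Carnot groups, meaning those whose distance is locally Lipschitz in charts off the diagonal.

Barilari, Mondino and Rizzi [BMR] removed analyticity for compact fat structures. Rizzi and Zhang [RZ] showed that it cannot be removed for all two-step structures.

Borza and Rizzi [BoR] proved that every MCP fails for the Martinet and Engel structures. Assuming the minimizing Sard property, they extended this to Carnot groups with an Engel quotient, to rank-two structures with $\Delta^3_x\ne\Delta_x^2$ at some point, and to generic structures of large dimension. They conjectured that the MCP fails whenever some geodesic satisfies the Goh condition and the strong generalized Legendre condition.

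### 1.2. Legendre forms

Let $X_1,\dots,X_m$ be a local orthonormal frame. Let $\mathfrak f_1=\mathbb R^m,\mathfrak f_2,\dots$ be the layers of the free Lie algebra on $e_1,\dots,e_m$. For $Z$ in this algebra, $X_Z$ is the vector field obtained by substituting $X_i$ for $e_i$. Put
$$\Delta^k_x=\{X_Z(x):Z\in\mathfrak f_1\oplus\dots\oplus\mathfrak f_k\}.$$

**Definition.** Let $k\ge3$, and let $\eta\in T_x^*M$ vanish on $\Delta_x^{k-1}$ but not on $\Delta^k_x$. View $\eta$ as the functional $Z\mapsto\langle\eta,X_Z(x)\rangle$ on $\mathfrak f_k$, extended by zero to the other layers. If $u\in\mathbb R^m\setminus\{0\}$ and $\eta\circ\operatorname{ad}_u=0$, we call
$$L(v,w)=\eta\big([v,\operatorname{ad}_u^{k-2}w]\big),\qquad v,w\in\mathbb R^m,$$
a *Legendre form of degree $k$ at $x$*. It is *semidefinite* if it is symmetric and $L(v,v)$ does not change sign. The zero form counts as semidefinite.

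Brackets of length $k$ are tensorial modulo $\Delta_x^{k-1}$. Hence Legendre forms, viewed on $\Delta_x$, depend neither on the frame nor on the metric. If $\Delta$ is equiregular, the Legendre forms at $x$ are those of the tangent Carnot group at $x$. A two-step distribution has no Legendre forms.

### 1.3. New results

**Theorem A.** *Let $M$ be compact and $(\Delta,g)$ real analytic, with $\Delta$ equiregular or of step at most three. If no Legendre form is semidefinite, then for every $\mu$ there is $N$ such that MCP$(0,N)$ holds. In particular, this applies when:*

1. *$\Delta$ is equiregular, of any step, and all its tangent Carnot groups are Lipschitz;*
2. *$\Delta$ is medium-fat, that is, $\Delta^2_x+[U,\Delta^2]_x=T_xM$ for all $x$ and all horizontal fields $U$ with $U(x)\neq0$.*

**Theorem B.** *If some Legendre form is semidefinite and nonzero, then MCP$(K,N)$ fails for all $K$, $N$ and $\mu$.*

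Theorem B assumes no compactness, analyticity, equiregularity or Sard property. We prove it also for rank-varying structures, given by possibly dependent fields $X_i$. In that case $u$ is required to be a minimal control, that is, orthogonal to $\{v:X_v(x)=0\}$.

**Theorem C.** *Let $M$ be compact and $2\le m<n$. There is a $C^\infty$-open and dense set of smooth rank-$m$ structures on $M$ for which the following are equivalent:*

1. *MCP$(K,N)$ holds for some $K$, $N$ and $\mu$;*
2. *for every $\mu$, MCP$(0,N)$ holds for some $N$;*
3. *there is no nonzero semidefinite Legendre form of degree three.*

*In particular, MCP$(0,N)$ holds for an open dense set of smooth two-step structures, with $N$ depending on the structure and on $\mu$.*

**Theorem D.** *A Carnot group is Lipschitz if and only if none of its Legendre forms is semidefinite.*

Case 1 of Theorem A follows from the general statement and Theorem D. In case 2 there are no Legendre forms.

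Theorems A, B and D also give a converse. For a compact analytic equiregular manifold on which no Legendre form is zero, *an MCP holds if and only if all tangent groups are Lipschitz*.

Theorem B implies the conjecture of [BoR]. Let $\lambda(t)\in(\Delta^2)^\perp$ be a Goh lift of a nonconstant geodesic with minimal control $u(t)$. Differentiating the Goh condition gives $\langle\lambda(t),[X_{u(t)},[X_i,X_j]]\rangle=0$ almost everywhere. So the classical form $\langle\lambda(t),[X_v,[X_{u(t)},X_w]]\rangle$, when nonzero, is a Legendre form of degree three. The strong Legendre condition makes it semidefinite and nonzero.

An Engel quotient produces a Legendre form of rank one. So does a point with $\Delta_x^3\neq\Delta_x^2$ in rank two. Hence the Sard hypothesis can be dropped from those two results of [BoR].

### 1.4. Examples and scope

*Theorem A applies in every step $s\ge3$.* Let $m=2s$, and let $\mathcal P_j$ be the real polynomials of degree at most $j$. Put $V_1=\mathcal P_{m-1}$ and $V_k=\mathcal P^*_{(s-k)(m-1)}$ for $2\le k\le s$. Choose a rational basis $\omega_i=\mathrm{ev}_{\tau_i}\wedge\beta_i$ of $\Lambda^2V_1^*$ with distinct $\tau_i\in\mathbb Q$. For $u,v\in V_1$ and $\zeta\in V_k$, $2\le k<s$, set
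$$[u,v](p)=\sum_i\omega_i(u,v)p(\tau_i),\qquad [u,\zeta](p)=\zeta(up),$$
and let the remaining brackets vanish.

The Jacobi identity holds because $\mathrm{ev}_{\tau_i}\wedge\omega_i=0$. We have $[V_1,V_1]=V_2$ because $\binom m2>(s-2)(m-1)$. Multiplication by $u\ne0$ is injective, so $[u,V_{k-1}]=V_k$ for $k\geq3$, and there are no Legendre forms. By Mal'cev's criterion the group has a compact quotient. Theorem A applies to every analytic metric on its distribution.

*Theorem B goes beyond Engel quotients.* The algebra with $[X_1,X_2]=X_4$, $[X_1,X_3]=X_5$ and $[X_2,X_4]=[X_3,X_5]=X_6$ has, up to scale, the single Legendre form $v_2^2+v_3^2$. So it has no Engel quotient, and it fails every MCP.

*The word "nonzero" is needed in Theorem B.* If $G$ is a Lipschitz group of step three, then $G\times\mathbb R$ has a zero Legendre form, and it satisfies an MCP by tensorization.

We do not classify the non-generic structures whose only semidefinite Legendre forms are zero. As in [BR], our $N$ is not explicit.

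**Credit for methods.** We use the index method of Agrachev–Sarychev [AS] and Agrachev–Lee [AL], and the horizontal semiconcavity strategy of [BR]. Forms of degree $k>3$ are analogues of the higher Legendre–Clebsch conditions [Kr]. An indefiniteness condition on the classical Legendre form is used in [RR] to study small balls. The proof of Theorem B is inspired by the Abresch–Gromoll excess estimate and by the failure of horizontal semiconcavity in the Engel group [MM]. The transversality argument is in the spirit of [CJT].

## 2. Preliminaries

Write
$$f_x=\tfrac12d(x,\cdot)^2,\qquad \nabla f=(X_if)_i,\qquad \mathcal L=\sum_i\big(X_i^2+(\operatorname{div}_\mu X_i)X_i\big).$$
Let $\mathfrak f=\mathfrak f_1\oplus\dots\oplus\mathfrak f_s$ be the free nilpotent algebra of step $s$, and $F$ its Carnot group. In a Carnot group, $\delta_\sigma$ denotes the dilations. We write $\operatorname{End}(a)$ for the endpoint of the curve from the identity with control $a\in L^2([0,1],\mathbb R^m)$.

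We use the following known facts.

**(F1)** [BR, Propositions 2.2 and 2.5]. Let $\mathcal O_x$ be the set of points joined to $x$ by a unique minimizing geodesic, which is normal with initial covector a regular point of $\exp_x$. This set is open and $f_x$ is smooth on it. It has full measure if $d(x,\cdot)$ is differentiable almost everywhere.

If all $\mathcal O_x$ have full measure and are geodesically star-shaped at $x$, then MCP$(0,N)$ is equivalent to $\mathcal Lf_x\le N$ on $\mathcal O_x$ for all $x$. Star-shapedness holds for analytic structures. By [ABB, Theorem 8.72], it also holds if no nonconstant normal geodesic has an abnormal segment.

**(F2)** [CLSW, Chapter 1, Theorem 7.3]. A continuous function on a Euclidean ball is $C$-Lipschitz if every smooth function touching it locally from below has gradient at most $C$ at the touching point.

**(F3)** [GN]. A locally $d$-Lipschitz function has a locally bounded weak horizontal gradient, and $|\nabla d(x,\cdot)|\le1$ almost everywhere. Such a function is a locally uniform limit of smooth functions whose horizontal gradients converge in $L^2_{\rm loc}$.

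**(F4)** [Be], [ABB, Chapter 10]. If the step is at most $s$, then locally $d(x,y)\le C|x-y|^{1/s}$. In privileged coordinates at a point $o$, the rescaled frames converge smoothly to complete homogeneous fields $\hat X_i$, which generate a nilpotent algebra of step at most $s$. The rescaled distances converge locally uniformly to the distance $\hat d$ of these fields. For $Z\in\mathfrak f_j$, we have $\hat X_Z(0)=0$ if and only if $X_Z(o)\in\Delta_o^{j-1}$.

### The model quadratic form

Let $\mathfrak g$ be a stratified algebra, $u\in\mathfrak g_1$ and $D=\operatorname{ad}_u$. Let $\eta\in\mathfrak g_k^*$, $k\ge2$, satisfy $\eta\circ D=0$. Then
$$\eta([DZ,Z'])=-\eta([Z,DZ']).\tag{1}$$
So $L(v,w)=\eta([v,D^{k-2}w])$ is symmetric for odd $k$ and skew for even $k$.

For $v\in L^2([0,1],\mathfrak g_1)$, let $\psi$ solve $\psi^{(k-1)}=v$ with $\psi(0)=\dots=\psi^{(k-2)}(0)=0$. By (1),
$$q_L(v):=\iint_{t<t'}\eta\big([e^{tD}v(t),e^{t'D}v(t')]\big)\,dt\,dt'=\int_0^1L(\psi,\psi^{(k-1)})\,dt.\tag{2}$$

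The *index* of a quadratic form is the supremum of the dimensions of subspaces on which it is positive definite.

**Lemma 1.** *If $L$ is not semidefinite, then $q_L$ has infinite index.*

*Proof.* Let $0\neq\chi\in C_c^\infty(0,1)$. If $k=2l+1$, choose $w$ with $(-1)^lL(w,w)>0$ and take $\psi=\chi w$. Then (2) equals $(-1)^lL(w,w)\int(\chi^{(l)})^2>0$.

If $k$ is even, choose $w,w'$ with $L(w,w')>0$ and take $\psi=\chi^{(k-1)}w+\chi w'$. Then (2) equals $2L(w,w')\int(\chi^{(k-1)})^2>0$.

In both cases, functions $\chi$ with disjoint supports give $q_L$-orthogonal vectors. ∎

## 3. A scale-invariant bound on covectors

In Sections 3 and 4 we assume that no Legendre form is semidefinite. Either $\Delta$ is equiregular of step $s$, or it has step at most $s=3$.

Fix a chart $\Omega$ with an orthonormal frame, and homogeneous $Z_1,\dots,Z_n\in\mathfrak f$ such that the $X_{Z_\alpha}$ form a basis on $\Omega$. Fix a compact set $S\subset\Omega$. Constants depend only on these data.

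A *test triple* $(x,y,\varphi)$ consists of $y\in S$, a point $x$ at small distance $r=d(x,y)>0$, and a smooth function $\varphi\le f_x$ near $y$ with $\varphi(y)=f_x(y)$. Put $\lambda=-d_y\varphi$, and define $\lambda^r\in\mathfrak f^*$ by
$$\lambda^r(Z)=r^{j-2}\langle\lambda,X_Z(y)\rangle,\qquad Z\in\mathfrak f_j.$$
Then
$$|\lambda|\le Cr^{2-s}|\lambda^r|.\tag{3}$$

**Proposition 2.** *There are $r_0,C>0$ such that $|\lambda^r|\le C$ for all test triples with $r\le r_0$.*

### Variation formulas

Let $ra(t)$, with $|a(t)|=1$, be the control of a minimizing geodesic $\gamma:[0,1]\to\Omega$ from $y$ to $x$. Let $P_t$ be the flow of $rX_{a(t)}$, and put $Y_i(t)=P_t^*X_i$. For $v\in L^2$, set
$$Y^v_t=\sum_iv_i(t)Y_i(t),\qquad W^v=\int_0^1Y_t^v\,dt,\qquad q(v)=\iint_{t<t'}\langle\lambda,[Y^v_t,Y^v_{t'}](y)\rangle\,dt\,dt'.$$

The time-one flow of the control $ra+\tau v$ is $P_1\circ R_\tau$, where $R_\tau$ is the time-one flow of $\tau Y_t^v$. This control therefore joins $y_\tau=R_\tau^{-1}(y)$ to $x$. Hence $\varphi(y_\tau)\le\frac12\|ra+\tau v\|^2$, with equality at $\tau=0$. The Volterra expansion gives
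$$\varphi(y_\tau)=\varphi(y)+\tau\langle\lambda,W^v(y)\rangle+\tfrac{\tau^2}2\big((W^v)^2\varphi(y)+q(v)\big)+o(\tau^2).$$
Consequently
$$ra_i(t)=\langle\lambda,Y_i(t)(y)\rangle,\qquad (W^v)^2\varphi(y)+q(v)\le\|v\|^2.\tag{4}$$
Thus $\gamma$ is normal with initial covector $\lambda$. Also $q(v)\le\|v\|^2$ on $\{v:W^v(y)=0\}$, a subspace of codimension at most $n$.

Let $A(t)\in\operatorname{Aut}(\mathfrak f)$ solve $A'=A\operatorname{ad}_{a(t)}$ with $A(0)=\mathrm{Id}$. Iterating $\frac d{dt}P_t^*X=rP_t^*[X_{a(t)},X]$ gives
$$Y_i(t)=\sum_{j=1}^sr^{j-1}X_{(A(t)e_i)_j}+O(r^s)$$
in $C^1$ near $y$, where $(\cdot)_j$ is the component in $\mathfrak f_j$. With (3) and (4), this yields
$$a_i(t)=\lambda^r(A(t)e_i)+O(r|\lambda^r|),\tag{5}$$
$$\langle\lambda,[Y_i(t),Y_j(t')](y)\rangle=\lambda^r([A(t)e_i,A(t')e_j])+O(r|\lambda^r|).\tag{6}$$
In (6), the brackets of length greater than $s$ carry a factor $r^{s-1}$, so they belong to the error term.

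### Proof of Proposition 2

Suppose there is a sequence of test triples with $r\to0$ and $|\lambda^r|\to\infty$.

*Step 1: passing to a limit.* Along a subsequence, $y\to\bar y$, $\lambda^r/|\lambda^r|\to\zeta\ne0$, and $a\rightharpoonup\bar a$ weakly-$*$. Then $A$ converges uniformly to the solution $\bar A$ associated with $\bar a$. Put $\zeta_t=\zeta\circ\bar A(t)\neq0$.

By (5), $\zeta_t$ vanishes on $\mathfrak f_1$. By (6), $q/|\lambda^r|$ converges in norm to
$$\bar q(v)=\iint_{t<t'}\zeta\big([\bar A(t)v(t),\bar A(t')v(t')]\big)\,dt\,dt'.$$
The index of $\bar q$ is at most $n$. Otherwise $q-\|\cdot\|^2$ would eventually be positive definite on a subspace of dimension $n+1$, contrary to (4).

*Step 2: $\bar a\ne0$.* Suppose $\bar a=0$. Then $\operatorname{End}(a)\to1$ in $F$, so there are controls $b$ with $\|b\|_\infty\to0$ and $\operatorname{End}(b)=\operatorname{End}(a)$.

The controls $a$ and $b$ have the same iterated integrals up to order $s$. So the curves from $y$ with controls $ra$ and $rb$ have endpoints that differ by $O(r^{s+1})$ in the chart. By (F4),
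$$r=d(y,x)\le r\|b\|_\infty+Cr^{(s+1)/s}=o(r),$$
a contradiction.

*Step 3: a second blow-up.* Let $k\geq2$ be the least integer for which $I=\{t:\zeta_t|_{\mathfrak f_k}\neq0\}$ is nonempty. Since $\zeta_t'=\zeta_t\circ\operatorname{ad}_{\bar a(t)}$, we have
$$\zeta_t([\bar a(t),\mathfrak f_{k-1}])=0\quad\text{for almost every }t.\tag{7}$$

The control $\bar a$ does not vanish almost everywhere on the open set $I$. If it did, $\zeta_t$ would be constant on each component of $I$. This would force $I=[0,1]$, contrary to Step 2.

Choose a Lebesgue point $t_0\in I\cap(0,1)$ of $\bar a$ at which (7) holds and $u=\bar a(t_0)\neq0$. Put $\eta=\zeta_{t_0}|_{\mathfrak f_k}$ and $D=\operatorname{ad}_u$. Then $\eta\ne0$ and $\eta\circ D=0$.

As $\varepsilon\to0$, we have $\bar a(t_0+\varepsilon\,\cdot)\to u$ in $L^1$. Since $\zeta_{t_0}$ vanishes below degree $k$, it follows that for $v,w\in\mathfrak f_1$,
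$$\varepsilon^{2-k}\zeta\big([\bar A(t_0+\varepsilon t)v,\bar A(t_0+\varepsilon t')w]\big)\longrightarrow\eta([e^{tD}v,e^{t'D}w])$$
uniformly in $t,t'\in[0,1]$. So the form $q_L$ associated with $(u,\eta)$ is a limit of rescaled restrictions of $\bar q$, and its index is at most $n$.

By Lemma 1, $L$ is semidefinite. This excludes $k=2$, where $L$ is skew and nonzero.

*Step 4: $L$ is a Legendre form at $\bar y$.* We must check that $\eta$ comes from a covector vanishing on $\Delta_{\bar y}^{k-1}$.

If $s=3$, then $k=3$ and $\eta=\zeta|_{\mathfrak f_3}$. The covectors $r\lambda/|\lambda^r|$ are bounded by (3). Any limit of them vanishes on $\Delta^2_{\bar y}$ and induces $\eta$.

If $\Delta$ is equiregular, let $\mathfrak i$ be the kernel of the homomorphism from $\mathfrak f$ onto the tangent algebra $\bigoplus_j\Delta^j_{\bar y}/\Delta_{\bar y}^{j-1}$. It is a graded ideal. Near $\bar y$, choose the $Z_\alpha$ adapted to the flag $(\Delta^j)$. For $Z\in\mathfrak i\cap\mathfrak f_j$, write
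$$X_Z=\sum_{\deg Z_\alpha\le j}c_\alpha X_{Z_\alpha},$$
where $c_\alpha(\bar y)=0$ when $\deg Z_\alpha=j$. Then
$$\lambda^r(Z)=\sum_\alpha c_\alpha(y)\,r^{j-\deg Z_\alpha}\lambda^r(Z_\alpha)=o(|\lambda^r|).$$
So $\zeta$ vanishes on $\mathfrak i$. Because $\mathfrak i$ is a graded ideal, so do $\zeta_{t_0}$ and $\eta$.

In both cases we have found a semidefinite Legendre form, a contradiction. ∎

**Corollary 3.** *The distance is locally Lipschitz in charts off the diagonal.*

*Proof.* Let a smooth function $\phi$ touch $d(x,\cdot)$ from below at $y\in S\setminus\{x\}$. Put $r=\min\{r_0,d(x,y)\}$. Choose $x'$ on a minimizing geodesic from $x$ to $y$ with $d(x',y)=r$. By the triangle inequality,
$$\Big(x',\ y,\ \tfrac12\big(\phi-d(x,x')\big)^2\Big)\tag{8}$$
is a test triple. Proposition 2 and (3) give $|d_y\phi|\le Cr^{1-s}$. Now apply (F2) and the symmetry of $d$. ∎

## 4. The sub-Laplacian bound and Theorem A

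We first introduce a condition that can replace analyticity. Given a frame near $x\in\mathbb R^n$ and covectors $\lambda,p$, let $\gamma$ be the normal geodesic from $(x,\lambda)$, with control $u(t)$. Set
$$p'(t)=-p(t)\,DX_{u(t)}(\gamma(t)),\quad p(0)=p,\qquad h_i(t)=\langle p(t),X_i(\gamma(t))\rangle.\tag{9}$$

Put $\nu=3n+1$. The vectors $h(0),\dots,h^{(\nu)}(0)$ are polynomials in $\lambda$, $p$ and the $\nu$-jet of the frame at $x$. Consider the $\nu$-jets for which they all vanish for some $p\ne0$ and some $\lambda$ with $u(0)\neq0$. Let $\mathcal Z$ be the closure of this set. It is semialgebraic.

**(G1)** The $\nu$-jet of the frame at $x$ does not belong to $\mathcal Z$.

**Lemma 4.** *Suppose the frame is analytic, or satisfies (G1) throughout $\Omega$. After decreasing $r_0$, for every test triple with $r\le r_0$ and every $p\in T_y^*M$, the function $h_i(t)=\langle p,Y_i(t)(y)\rangle$ satisfies*
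$$|h(0)|\le C\|h\|_{L^2}.$$

*Proof.* The function $h$ is the one in (9), for the geodesic starting at $(y,\lambda)$. Let $\lambda(t)$ be the normal lift of this geodesic, and put $z(t)=\lambda(t)^r\in\mathfrak f^*$. Then $z(e_i)=a_i$. For $Z\in\mathfrak f_s$, write $[X_i,X_Z]=\sum_\alpha c_{iZ}^\alpha X_{Z_\alpha}$. The geodesic and adjoint equations become
$$\gamma'=r\sum_iz(e_i)X_i(\gamma),\qquad p'=-r\sum_iz(e_i)\,p\,DX_i(\gamma),$$
$$z(Z)'=\begin{cases}\sum_iz(e_i)\,z([e_i,Z]),&\deg Z<s,\\[2pt] \sum_{i,\alpha}z(e_i)\,c_{iZ}^\alpha(\gamma)\,r^{s+1-\deg Z_\alpha}z(Z_\alpha),&\deg Z=s.\end{cases}$$

This system contains no negative powers of $r$. Since $|a|=1$, Proposition 2 and Gronwall's lemma bound $z(t)$. So $(\gamma,z,r)$ stays in a fixed compact subset of $\Omega\times\mathfrak f^*\times[0,1]$. Differentiating along the system gives
$$h_i^{(k)}=\langle p(t),B_{ik}(\gamma,z,r)\rangle$$
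for certain $\mathbb R^n$-valued functions $B_{ik}$. We claim that for some uniform $J$ and $C$,
$$|h^{(J)}(t)|\le C\sum_{k<J}|h^{(k)}(t)|,\qquad t\in[0,1].\tag{10}$$

*Analytic case.* The ring of analytic germs at a point is Noetherian. So near each point of the compact set there is $J$ such that every $B_{iJ}$ is a combination, with analytic coefficients, of the $B_{jk}$ with $k<J$. Differentiating along the system gives such a relation for every larger $J$, on the same neighbourhood. A finite cover yields (10).

*Case (G1).* The jets of the frame along our geodesics lie in a compact semialgebraic set $\mathcal K$ disjoint from $\mathcal Z$. Minimize $\sum_{k\le\nu}|h^{(k)}(0)|$ over jets in $\mathcal K$ and covectors with
$$|p|=1,\qquad|u(0)|=r,\qquad|\lambda|\le Cr^{2-s}.$$
The minimum is a positive semialgebraic function of $r$. It is therefore at least $r^b$ for small $r$, for some positive integer $b$. Applying this at time $t$ gives
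$$r^b|p(t)|\le\sum_{k\le\nu}|h^{(k)}(t)|.\tag{11}$$

The entries of $B_{ik}$ are universal polynomials in $z$, $r$ and the derivatives of the $X_j$ and the $c^\alpha_{jZ}$. Each spatial differentiation in the system comes with a factor $r$. So a monomial containing a derivative of order $l$ is divisible by $r^l$.

Modulo $r^b$, all the $B_{ik}$ therefore involve a fixed finite set of variables. By Hilbert's basis theorem, there is $J>\nu$ such that each $B_{iJ}$ is, modulo $r^b$, a polynomial combination of the $B_{jk}$ with $k<J$. Hence
$$|h^{(J)}(t)|\le C\sum_{k<J}|h^{(k)}(t)|+Cr^b|p(t)|,$$
and (11) gives (10).

*Conclusion.* Consider the functions satisfying (10), normalized by $\sum_{k<J}|h^{(k)}(0)|=1$. By Gronwall's lemma they are bounded in $C^J$, hence precompact in $C^{J-1}$. Zero is not a limit point, so their $L^2$ norms are bounded below. ∎

**Proposition 5.** *Under the hypotheses of Lemma 4, $\mathcal L\varphi(y)\le C$ for all test triples with $r\le r_0$.*

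*Proof.* Fix $i$. By Lemma 4, the functional $h\mapsto h_i(0)=\langle p,X_i(y)\rangle$ is bounded by $C\|h\|_{L^2}$. Represent it by some $v\in L^2$ with $\|v\|\le C$. Since $\langle h,v\rangle_{L^2}=\langle p,W^v(y)\rangle$ for all $p$, we get $W^v(y)=X_i(y)$. Therefore, using (4),
$$X_i^2\varphi(y)=(W^v)^2\varphi(y)-[X_i,W^v]\varphi(y)\le\|v\|^2-q(v)+\int_0^1\langle\lambda,[Y_i(0),Y_t^v](y)\rangle\,dt.$$
The right side is bounded by (6) and Proposition 2. Finally, $|\nabla\varphi(y)|=r$ by (4), which bounds the first-order part of $\mathcal L\varphi(y)$. ∎

The next statement contains Theorem A.

**Theorem 6.** *Let $M$ be compact, and let $\Delta$ be equiregular or of step at most three, with no semidefinite Legendre form. Suppose the structure is analytic, or that every point has a chart and an orthonormal frame satisfying (G1). Then for every $\mu$, MCP$(0,N)$ holds for some $N$.*

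*Proof.* Cover $M$ by the interiors of finitely many compact sets $S$ as above, and take the smallest $r_0$.

By Corollary 3 and (F1), each $\mathcal O_x$ has full measure. Under (G1), no nonconstant normal geodesic has an abnormal segment, since such a segment would give $h\equiv0$ in (9) with $p\neq0$. So in both cases the sets $\mathcal O_x$ are star-shaped.

For $y\in\mathcal O_x$, apply Proposition 5 to the triple (8) with $\phi=d(x,\cdot)$. This gives $1+r\mathcal L\phi(y)\le C$. Hence
$$\mathcal Lf_x(y)=1+d(x,y)\,\mathcal L\phi(y)\le1+C\max\{1,\operatorname{diam}(M)/r_0\}.$$
We conclude by (F1). ∎

## 5. Perturbations of a line and Theorem D

Let $\mathfrak g,u,D,\eta,L$ be as in Section 2, with $k\ge3$. For $v\in L^2$, let $\psi$ be as in (2), and put
$$y_j=\int_0^1\frac{(1-t)^j}{j!}v(t)\,dt,\qquad w(v)=\sum_{j\ge0}(-D)^jy_j.$$
Both $w$ and $q_L$ are continuous along weakly convergent sequences, since $q_L$ has a bounded kernel.

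**Lemma 7.** *(a) Let $\Lambda=\log\big(\exp(-u)\operatorname{End}(u+\sigma v)\big)$. Uniformly for $v$ bounded in $L^2$,*
$$\Lambda=\sigma w(v)+O(\sigma^2),\qquad\eta(\Lambda)=\tfrac12\sigma^2q_L(v)+O(\sigma^3).$$

*(b) Let $k=2l+1$, and let $\mathfrak h$ be a graded subalgebra on which $\eta$ vanishes. If $\beta\in\mathfrak g_1$ and $w(v)-\beta\in\mathfrak h$, then*
$$q_L(v)-\eta([w(v),\beta])=(-1)^l\int_0^1L(\psi^{(l)},\psi^{(l)})\,dt.$$

*Proof.* (a) Write the curve with control $u+\sigma v$ as $c(t)\exp(tu)$. Then $c^{-1}c'=\sigma e^{tD}v(t)$, so
$$\log c(1)=\sigma\int_0^1e^{tD}v\,dt+\frac{\sigma^2}2\iint_{t<t'}[e^{tD}v(t),e^{t'D}v(t')]\,dt\,dt'+O(\sigma^3).$$
Now use $\Lambda=e^{-D}\log c(1)$, together with $\eta\circ D=0$ and $\eta|_{\mathfrak g_1}=0$.

(b) By (1), $\eta([w(v),\beta])=L(y_{k-2},\beta)$. Also $\psi^{(i)}(1)=y_{k-2-i}$ for $0\le i\le k-2$. Integrating (2) by parts $l$ times shows that the left side equals
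$$L(y_{k-2},y_0-\beta)+\sum_{i=1}^{l-1}(-1)^iL(y_{k-2-i},y_i)+(-1)^l\int_0^1L(\psi^{(l)},\psi^{(l)})\,dt.$$
Since $\mathfrak h$ is graded, it contains $y_0-\beta$ and all $D^jy_j$ with $j\geq1$. By (1), each boundary term is, up to sign, $\eta$ applied to a bracket of two of these elements. So the boundary terms vanish. ∎

**Proof of Theorem D.** If no Legendre form is semidefinite, the group is Lipschitz by Corollary 3.

Conversely, suppose the group is Lipschitz and $L$ is a semidefinite Legendre form. Normalize $|u|=1$, and take any $Z\in\mathfrak g_k$. Let $a_\sigma$ be a minimizing control from the identity to $\exp(u)\exp(\sigma^2Z)$.

Then $\int a_\sigma=u$, and the Lipschitz property gives $\|a_\sigma\|^2\le1+C\sigma^2$. So $a_\sigma=u+\sigma v_\sigma$ with $v_\sigma$ bounded in $L^2$. By Lemma 7(a), any weak limit point $v$ as $\sigma\to0$ satisfies
$$w(v)=0,\qquad q_L(v)=2\eta(Z).$$

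Since $Z$ is arbitrary, $q_L$ takes both signs on $\ker w$. This is impossible if $L=0$. If $L\neq0$, then $k$ is odd, and it contradicts Lemma 7(b) with $\mathfrak h=0$ and $\beta=0$. ∎

## 6. Proof of Theorem B

In this section the fields $X_i$ may be dependent. Let $L\neq0$ be a semidefinite Legendre form at $o$, associated with $(u,\eta)$. Its degree is odd, say $k=2l+1$. Normalize so that $|u|=1$ and $L\ge0$. Let $s$ be the step at $o$, and put $D=\operatorname{ad}_u$ on $\mathfrak f$. Suppose that MCP$(K,N)$ holds.

### Step 1: Laplacian comparison

We show that there is $N'$ such that, for every $x$,
$$\mathcal Lf_x\le N'\quad\text{on }B(x,1),\text{ in the sense of distributions}.\tag{12}$$
Inequalities of this kind are well known, see [Gi]. We include a proof to make clear that no Sard property is needed.

Ohta's definition provides $N'=N'(K,N)$ and a measure $\Pi$ on minimizing geodesics $\gamma:[0,1]\to M$ starting at $x$, whose time marginals satisfy
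$$\Pi_1=\mu|_{B(x,1)},\qquad\Pi_t\le t^{-N'}\mu.$$
Let $a$ be the minimal control of $\gamma$, and $\ell=|a|$ its length. By (F3) and the bound on $\Pi_t$, for $\Pi$-almost every $\gamma$,
$$\int_{1/2}^1t\ell^2\,dt=f_x(\gamma_1)-f_x(\gamma_{1/2})=\int_{1/2}^1\langle\nabla f_x(\gamma_t),a(t)\rangle\,dt.$$
Since $|\nabla f_x(\gamma_t)|\le t\ell$, equality in the Cauchy–Schwarz inequality gives $\nabla f_x(\gamma_t)=ta(t)$ almost everywhere.

Hence, for $0\le\chi\in C_c^\infty(B(x,1))$ and $\frac12\le t<1$,
$$-\int_t^1\!\!\int\langle\nabla\chi,\nabla f_x\rangle\,d\Pi_\tau\,\frac{d\tau}\tau=\int\chi\,d\Pi_t-\int\chi\,d\Pi_1\le(t^{-N'}-1)\int\chi\,d\mu.$$
As $\tau\to1$, the measures $\Pi_\tau$ converge weakly to $\Pi_1$ and have uniformly bounded densities. So they converge against bounded Borel functions. Dividing by $1-t$ and letting $t\to1$ proves (12).

### Step 2: lifting to the free group

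By (F4), inequality (12) passes to the tangent cone at $o$. For every $x\in\mathbb R^n$,
$$\sum_i\hat X_i^2\big(\tfrac12\hat d(x,\cdot)^2\big)\le N'\quad\text{on }\mathbb R^n.$$

The fields $\hat X_i$ define a transitive right action of $F$ on $\mathbb R^n$. The stabilizer of $0$ is $H_0=\exp\mathfrak h_0$, where $\mathfrak h_0=\{Z:\hat X_Z(0)=0\}$ is graded. By (F4), $\eta$ vanishes on $\mathfrak h_0$. Since $u$ is a minimal control, so does the functional $Z\mapsto\langle u,(Z)_1\rangle$.

The submersion $g\mapsto0\cdot g$ maps the left-invariant frame of $F$ to $(\hat X_i)$. By lifting curves, $\hat d(0\cdot g_0,0\cdot g)=d_F(H_0g_0,g)$.

For a subalgebra $\mathfrak h$, put $f_{\mathfrak h}=\frac12d_F(\exp\mathfrak h,\cdot)^2$. Let $\mathcal L_F$ be the sub-Laplacian of $F$. Pulling back the last inequality and translating by $g_0=\exp(Tu)$, we obtain
$$\mathcal L_Ff_{\mathfrak h}\le N'\tag{13}$$
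for $\mathfrak h=e^{-TD}\mathfrak h_0$ and every $T$.

The Plücker coordinates of $e^{-TD}\mathfrak h_0$ are polynomials in $T$. So these subalgebras have a limit as $T\to+\infty$, and from now on $\mathfrak h$ denotes this limit. It has the following properties.

* It satisfies (13), because the distance functions converge locally uniformly.
* It is $D$-invariant, because translating $T$ does not change the limit.
* It is graded, because $\delta_\rho e^{-TD}\mathfrak h_0=e^{-\rho TD}\mathfrak h_0$.
* Both $\eta$ and $\langle u,(\cdot)_1\rangle$ vanish on it, because both are invariant under $e^{TD}$.

Put $H=\exp\mathfrak h$.

### Step 3: the rescaled excess blows up

Let $\beta(g)=(\log g)_1$ and $\xi(g)=\langle u,\beta(g)\rangle$. The homomorphism $\xi$ is 1-Lipschitz and vanishes on $H$. So the excess $E=f_{\mathfrak h}-\frac12\xi^2$ is nonnegative, and $E(\exp u)=0$. Define
$$E_\sigma(g)=\sigma^{-2}E(\exp(u)\,\delta_\sigma g).$$
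Then
$$E_\sigma\ge0,\qquad E_\sigma(1)=0,\qquad\mathcal L_FE_\sigma\le N'.\tag{14}$$

**Claim.** *If $\sigma_j\to0$, $g_j\to g$ and $E_{\sigma_j}(g_j)$ is bounded, then $L(\beta(g),\beta(g))=0$.*

Let $a_j$ be the control of a shortest curve from $H$ to $\exp(u)\delta_{\sigma_j}g_j$. Since $\int\langle a_j,u\rangle=1+\sigma_j\xi(g_j)$, we have
$$\|a_j-u\|^2=\sigma_j^2\big(2E_{\sigma_j}(g_j)+\xi(g_j)^2\big).$$
So $a_j=u+\sigma_jv_j$, with $v_j\rightharpoonup v$ along a subsequence. Because $\exp u$ normalizes $H$,
$$\Theta_j=\log\big(\exp(-u)\operatorname{End}(a_j)(\delta_{\sigma_j}g_j)^{-1}\big)\in\mathfrak h.$$
Lemma 7(a), the Baker–Campbell–Hausdorff formula and $k\ge3$ give
$$\Theta_j=\sigma_j\big(w(v_j)-\beta(g_j)\big)+O(\sigma_j^2),$$
$$0=\eta(\Theta_j)=\tfrac12\sigma_j^2\big(q_L(v_j)-\eta([w(v_j),\beta(g_j)])\big)+O(\sigma_j^3).$$

In the limit, $w(v)-\beta(g)\in\mathfrak h$, and Lemma 7(b) gives $\int L(\psi^{(l)},\psi^{(l)})=0$. Since $L\ge0$, the function $\psi^{(l)}$ takes values in $\ker L$. As $k-2\ge l$, it follows that $y_0=\psi^{(k-2)}(1)\in\ker L$.

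The vector $c=y_0-\beta(g)$ lies in $\mathfrak h$, which is a $D$-invariant subalgebra. So $L(c,c)=\eta([c,D^{k-2}c])=0$, and $c\in\ker L$. Hence $\beta(g)\in\ker L$, which proves the claim.

### Step 4: a barrier

Let $\mathcal B=\{g:|\log g|<1\}$, for a Euclidean norm on $\mathfrak f$. Set
$$\vartheta(g)=R\,L(\beta(g),\beta(g))-|\log g|^2.$$
We have $\mathcal L_F\big(L(\beta,\beta)\big)=2\operatorname{tr}L>0$. So we can fix $R$ such that $\mathcal L_F\vartheta\ge N'+1$ on $\mathcal B$.

For small $\sigma$, the function $U=E_\sigma-\vartheta$ is at least $\frac12$ on $\partial\mathcal B$. Otherwise there are $\sigma_j\to0$ and $g_j\to g$ in $\partial\mathcal B$ with
$$0\le E_{\sigma_j}(g_j)<\vartheta(g_j)+\tfrac12.$$
The claim then gives $\vartheta(g)=-1$, which is impossible.

Fix such a $\sigma$. By (14), $U(1)=0$ and $\mathcal L_FU\le-1$ on $\mathcal B$. The function $\chi=(\frac14-U)_+$ on $\mathcal B$ is nonzero and compactly supported. By (F3) it is an admissible test function. Thus
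$$0<\int_{\mathcal B}\chi\le\int_{\mathcal B}\langle\nabla U,\nabla\chi\rangle=-\int_{\mathcal B}|\nabla\chi|^2\le0.$$
This contradiction proves Theorem B. ∎

## 7. Proof of Theorem C

For a unit vector $u\in\mathbb R^m$, put
$$\mathcal E_u=\mathfrak f_1\oplus\mathfrak f_2\oplus[\mathfrak f_1,[u,\mathfrak f_1]].$$
By rotation invariance, these spaces form a vector bundle over the sphere. By the Jacobi identity, $[u,\mathfrak f_2]\subset\mathcal E_u$.

Given a frame on a chart $\Omega$, define a section of the dual bundle over $\Omega\times\mathbb S^{n-1}\times\mathbb S^{m-1}$ by
$$\Phi(x,\eta,u)=\big(Z\mapsto\langle\eta,X_Z(x)\rangle\big)\in\mathcal E_u^*.$$

**(G2)** $\Phi$ is transverse to the zero section at each of its zeros over $x$.

Let $\mathcal G$ be the set of structures for which every point has a chart and an orthonormal frame satisfying (G1) and (G2) at that point.

**Lemma 8.** *$\mathcal G$ is open and dense.*

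*Proof.* Both conditions are open conditions on the $\nu$-jet of the frame. Nearby structures have nearby frames, and $M$ is compact. So $\mathcal G$ is open.

For density, cover $M$ by finitely many compact sets, each contained in a coordinate ball. By openness, we can treat these sets one at a time. Near one of them, replace a frame $X$ by $X+P$, and cut the perturbation off inside the ball. Here $P$ is a small $m$-tuple of polynomial fields of degree at most $\nu$. We show that almost every such $P$ works.

*Condition (G1).* In (9), fix the $0$-jet of the frame, a covector $p\ne0$, and $\lambda$ with $u=u(0)\ne0$. Then $X_u(x)\ne0$, since $\langle\lambda,X_u(x)\rangle=|u|^2$. Choose $0\ne w\perp u$. We have $\langle w,h'(t)\rangle=\langle p(t),[X_{u(t)},X_w]\rangle$. Differentiating gives, for $k\ge1$,
$$\langle w,h^{(k)}(0)\rangle=\big\langle p,\ D^kX_w(X_u,\dots,X_u)-D^kX_u(X_u,\dots,X_u,X_w)\big\rangle+\rho_k,$$
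where $\rho_k$ depends only on $\lambda$, $p$ and the $(k-1)$-jet.

The derivatives of $X_w$ and of $X_u$ are independent variables. So the equation $\langle w,h^{(k)}(0)\rangle=0$ is a nontrivial affine condition on the derivatives of order $k$. The equations for $k=1,\dots,\nu$ thus have codimension $\nu$.

Eliminating $(\lambda,p)$ lowers the codimension by at most $2n$. Taking the closure of a semialgebraic set does not change its dimension. Hence $\operatorname{codim}\mathcal Z\ge n+1$. The map $(x,P)\mapsto j^\nu_x(X+P)$ is a submersion. So for almost every $P$, these jets avoid $\mathcal Z$ for all $x$.

*Condition (G2).* By parametric transversality, it suffices to show that the derivative of $\Phi$ with respect to $P$ is onto at each zero. At a zero, $\eta$ annihilates the frame. Choose affine coordinates centred at $x$ with $X_i(0)=\partial_i$ and $\eta=dx_n$.

Perturb $X_i$ in the direction $\alpha_i(x_1,\dots,x_m)\partial_n$, where the $\alpha_i$ are homogeneous polynomials of degree $j-1$ and $j\in\{1,2,3\}$. Put $\alpha=\sum\alpha_i\,dx_i$. The functional $Z\mapsto\langle\eta,X_Z(0)\rangle$ does not change in degrees below $j$. In degree $j$, its variation is respectively
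$$e_a\mapsto\alpha_a,\qquad[e_a,e_b]\mapsto d\alpha(e_a,e_b),\qquad[e_a,[e_b,e_c]]\mapsto\partial_a\,d\alpha(e_b,e_c).$$
Elements of $\mathfrak f_2^*$ are constant 2-forms. Elements of $\mathfrak f_3^*$ are closed 2-forms with linear coefficients, closedness being the Jacobi identity. By the Poincaré lemma, the variations above exhaust $\mathfrak f_j^*$. By triangularity, we obtain all of $(\mathfrak f_1\oplus\mathfrak f_2\oplus\mathfrak f_3)^*$, and hence all of $\mathcal E_u^*$. ∎

Now take a structure in $\mathcal G$. The implication 2 ⇒ 1 is trivial, and 1 ⇒ 3 is Theorem B.

Assume 3. We show that $\Phi$ has no zeros. Define $\theta_u\in\mathfrak f_3^*$ by
$$\theta_u([a,[b,c]])=\langle a,c\rangle\langle u,b\rangle-\langle a,b\rangle\langle u,c\rangle.$$
Then $\theta_u\circ\operatorname{ad}_u=0$ and $\theta_u([v,[u,v]])=|v|^2-\langle u,v\rangle^2$.

If $\Phi$ had a zero, it would be transverse by (G2). By the implicit function theorem, the equation
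$$\Phi(x,\eta,u)=\varepsilon\,\theta_u|_{\mathcal E_u}$$
would then have a solution for small $\varepsilon>0$. Such a solution gives a nonzero semidefinite Legendre form of degree three, contrary to 3.

Since $\Phi$ has no zeros, no nonzero covector annihilates $\Delta^3_x$. So the step is at most three. For the same reason, no Legendre form is zero. Together with 3, this shows that no Legendre form is semidefinite. Theorem 6, in the case (G1), now gives 2. ∎
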